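\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title[stationary harmonic maps into Alexandrov spaces]
{Interior continuity of two-dimensional stationary harmonic maps
into Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58E20; Secondary 53C23, 49Q20}
\keywords{stationary harmonic maps, curvature bounded below,
Hopf differential, interior continuity}

\begin{abstract}
Gr\"uter and Schoen proved that stationary harmonic maps from surfaces into
smooth compact manifolds are continuous, and C.-C.~Lin proved the same for maps
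into Almgren's space of unordered $Q$-tuples. The latter target is singular and
has no upper curvature bound. In this article we show that a lower curvature
bound is all that is needed. We prove that every stationary harmonic map from a
two-dimensional domain into a noncollapsed Alexandrov space of curvature at
least $-1$ is locally H\"older continuous. The exponent and the constants in the
small-energy estimate depend only on the dimension of the target and on a lower
bound for the volume of its unit balls. No minimality is assumed.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Gr81}, Gr\"uter proved that weakly conformal surfaces of bounded mean
curvature and finite area are continuous. The corresponding theorem for
stationary harmonic maps from surfaces into compact Riemannian manifolds is due
to Schoen \cite{Sch} and Gr\"uter \cite{Gr86}. H\'elein \cite{He} and Rivi\`ere
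\cite{Ri} later removed the assumption of stationarity. The central step in
Gr\"uter's argument is a monotonicity formula in the target. It comes from a
lower bound on the Hessian of the squared distance, that is, from an
\emph{upper} bound on the curvature.

Upper curvature bounds also govern most of the theory for singular targets,
which began with Gromov and Schoen \cite{GS} and Korevaar and Schoen \cite{KS}.
Lower curvature bounds have been studied mainly on the domain (see \cite{ZZ},
\cite{GJZ}, \cite{Gen}). When the target is an Alexandrov space with curvature
bounded \emph{below}, two-dimensional energy minimizers are H\"older continuous
by the work of Lytchak and Wenger \cite{LW16}, which relies on comparison maps.
For critical points that need not minimize, the results we know concern one
singular target, Almgren's space
$\mathbf{Q}_Q(\R^n)=(\R^n)^Q/\mathfrak{S}_Q$. There C.-C.~Lin \cite{Lin} proved
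continuity on two-dimensional domains, Hirsch and Spolaor \cite{HS} improved this
to H\"older continuity, and Lee \cite{Lee} has recently treated domains of higher
dimension. These proofs use the flat and conical structure of
$\mathbf{Q}_Q(\R^n)$ in an essential way.

In this article we ask whether the theorem of Gr\"uter and Schoen holds for all
Alexandrov spaces with curvature bounded below. This class contains convex
hypersurfaces of arbitrary regularity, quotients of closed manifolds by compact
groups of isometries, and limits of manifolds with a lower sectional curvature
bound. We have not found the question answered in the literature, even for the
boundary of a general convex body. Theorem \ref{thm:main} answers it
affirmatively for every compact target, and for every complete target whose unit
balls have volume bounded below. The estimate is uniform over this class. The
examples in Section \ref{ss:ex} show that neither the volume bound nor
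stationarity under domain-variations can be dropped. They also show that
H\"older cannot be improved to Lipschitz. Domains of dimension three or more are
not treated here.

The proof has two parts, and its plan is taken from \cite{Lin}. In the first
part the domain-variations make the Hopf differential holomorphic. Gr\"uter
\cite{Gr86} and Lin then append a harmonic function to the map so that it becomes
conformal. We need only quasiconformality, so a linear function is enough.

In the second part we use the range-variations. Lin's key observation is that,
seen from any point of $\mathbf{Q}_Q(\R^n)$, all scales are conical apart from
boundedly many gaps of bounded ratio. His nested admissible balls carry the local
monotonicity formulas across the gaps. A general Alexandrov space has no conical
scales, but it has a substitute. The number of separated points on a sphere is
monotone in the radius and bounded, so it is constant apart from boundedly many
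gaps. We call an annulus \emph{admissible} if this number is constant over a
slightly larger range of radii. On such an annulus we build a function which is
comparable to the distance from the center and is strictly convex transversally
to its gradient. Crossing the gaps in Lin's manner, we obtain the Hardy
inequality
\[
\int \zeta\,\frac{|\nabla U|^2}{d(q,U)}
\le C\int \big(|\nabla U|\,|\nabla\zeta|+\zeta\,|\nabla U|^2\big)
\]
for the enlarged map $U$, for every point $q$ of the target and every cut-off
function $\zeta$ (Proposition \ref{prop:hardy}).

This is weaker than a monotonicity formula. It does not directly give the lower
density bound by which \cite{Gr81}, \cite{Lin} and \cite{HS} exclude long thin
tentacles. We exclude them by using the topology of the plane instead. A disc of
small area is cut by the level sets of the distance to its boundary into pieces
with short \emph{connected} boundaries. We apply the Hardy inequality to each
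piece with its own center $q$ and integrate over the levels. The left side then
gains a logarithm and the right side does not (Lemma \ref{lem:key}).

Several tools are borrowed. The counting argument behind the convexity is
Perelman's \cite{Per} (see also \cite{FMY}, and \cite{Nep} for sharper convex
functions). Counting the bad scales of a monotone quantity is familiar from
\cite{CN}. Cutting a surface along the level sets of a distance function appears
in Gromov's width estimates \cite{Gro}. Describing harmonic maps by their
compositions with convex functions goes back to Ishihara \cite{Is}, and gradient
flows are used for this purpose in \cite{LS}. For smooth minimal submanifolds of
smooth manifolds, area bounds under a lower curvature bound are known from
\cite{HK} and \cite{Br}. Those arguments use the normal exponential map, which is
not available here.

\section{Preliminaries}

We gather here the facts about Alexandrov spaces and Sobolev maps that will be
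used. Our references for the former are \cite{BGP}, \cite{AKP} and \cite{Pet}.
We write $\D_r(x)$ for an open disc in $\R^2$, $\D_r=\D_r(0)$, and $B_r(q)$ for
an open ball in the target.

For $n\ge1$ and $v>0$, let $\mathcal{A}(n,v)$ be the class of complete
$n$-dimensional Alexandrov spaces $X$ of curvature $\ge-1$ such that
$\mathcal{H}^n(B_1(p))\ge v$ for all $p\in X$. After rescaling, every compact
finite-dimensional Alexandrov space belongs to one of these classes. We shall
work mostly in
\[
Y=X\times\R^2,\qquad N=n+2 .
\]
This is an $N$-dimensional Alexandrov space of curvature $\ge-1$ in which all
spheres are nonempty. By the inequalities of Bishop and Bishop--Gromov, the
product measure on $Y$ satisfies
\begin{equation}\label{eq:vol}
c(n,v)\,r^N\le\vol B_r(y)\le C(n)\,r^N,\qquad y\in Y,\quad 0<r\le1 .
\end{equation}

Let $\tilde\angle(z,q,z')$ denote the comparison angle at $q$ in the hyperbolic
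plane. A hyperbolic triangle with sides $a,b,c$ and angle $\theta$ opposite to
$c$ satisfies
\begin{equation}\label{eq:half}
\sinh^2\tfrac c2=\sinh^2\tfrac{a-b}2+\sinh a\,\sinh b\,\sin^2\tfrac\theta2 .
\end{equation}
We use the following standard facts.
\begin{enumerate}
\item[(A1)] The angle $\tilde\angle(z,q,z')$ does not decrease when $z$ and $z'$
move towards $q$ along shortest paths. It is at most the angle between these
paths.
\item[(A2)] The space of directions $\Sigma_y$ at a point of a $k$-dimensional
Alexandrov space is a compact $(k-1)$-dimensional Alexandrov space of curvature
$\ge1$. For $0<\sigma\le1$, a $\sigma$-separated subset of $\Sigma_y$ has at most
$C(k)\sigma^{1-k}$ points.
\item[(A3)] Let $y\ne z$ and $y_j\to y$, and suppose that directions of shortest
paths from $y$ to $y_j$ converge to $\xi\in\Sigma_y$. Then
\[
\frac{d(z,y_j)-d(z,y)}{d(y,y_j)}\longrightarrow-\cos\angle_y(\xi,z).
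\]
Here $\angle_y(\xi,z)$ is the least angle between $\xi$ and the direction of a
shortest path from $y$ to $z$.
\end{enumerate}

\begin{lemma}\label{lem:equator}
Let $y\in Y$, $\xi_0\in\Sigma_y$ and $0<\sigma\le1$. A $\sigma$-separated subset
of $\{\xi\in\Sigma_y:|\angle(\xi,\xi_0)-\frac\pi2|\le\frac\sigma4\}$ has at most
$C(N)\sigma^{2-N}$ points.
\end{lemma}

\begin{proof}
Join each point of the subset to $\xi_0$ by a shortest path in $\Sigma_y$.
Suppose two of these paths meet at $\xi_0$ at an angle $\theta$. Hinge comparison
with the unit sphere gives $\sigma\le\frac\sigma2+\theta$. So the initial
directions are $\frac\sigma2$-separated, and we apply (A2) to the space
$\Sigma_y$ at the point $\xi_0$.
\end{proof}

A function $F$ is \emph{$K$-concave} if $F(\gamma(t))-Kt^2/2$ is concave along
unit speed shortest paths $\gamma$. If the space has boundary, this is required
on its double. A Lipschitz $K$-concave function has a gradient flow $\Phi_F^s$,
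$s\ge0$. For $K>0$ put $\vartheta(s)=(e^{Ks}-1)/K$. By \cite[Lemma 2.1.4]{Pet},
for $s\ge s'\ge0$,
\begin{multline}\label{eq:flow}
d\big(\Phi_F^s(p),\Phi_F^{s'}(p')\big)^2\le e^{2Ks'}\Big[d(p,p')^2
+\operatorname{Lip}(F)^2\,\vartheta(s-s')^2\\
+\big(2F(p)-2F(p')+K\,d(p,p')^2\big)\vartheta(s-s')\Big].
\end{multline}
For a point $z$ of $X$ or of $Y$ we write
\[
F_z=\min\{d(z,\cdot)^2,1\}.
\]
This function is $2$-Lipschitz. It is $3$-concave because $2\coth1<3$.

Let $\Omega\subset\R^2$ be open. A measurable map $u:\Omega\to X$ belongs to
$W^{1,2}_{\rm loc}(\Omega,X)$ if the functions $d(z,u)$, $z\in X$, belong to
$W^{1,2}_{\rm loc}(\Omega)$ and their gradients have a common bound in
$L^2_{\rm loc}$. By \cite[Sections 4 and 11]{LW17}, for almost every $x$ there is
a positive semidefinite quadratic form $g_u(x)$ on $\R^2$ such that
\[
\operatorname*{ap\,lim}_{x'\to x}
\frac{d(u(x'),u(x))-\sqrt{g_u(x)(x'-x,x'-x)}}{|x'-x|}=0 .
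\]
We put
\[
|\nabla u|^2=\tr g_u,\qquad E(u;\Omega)=\int_\Omega|\nabla u|^2 .
\]
Up to normalization, $E$ is the energy of \cite{KS}. We have
$|\nabla(F\circ u)|\le\operatorname{Lip}(F)|\nabla u|$ almost everywhere, for
every Lipschitz function $F$. The \emph{Hopf differential} of $u$ is
$\varphi\,dz^2$, where
\[
\varphi=(g_u)_{11}-(g_u)_{22}-2i\,(g_u)_{12}.
\]
The two eigenvalues of $g_u$ are $\frac12(|\nabla u|^2\pm|\varphi|)$.

\begin{lemma}\label{lem:direction}
Let $U\in W^{1,2}_{\rm loc}(\Omega,Y)$ and let $Z\subset Y$ be finite. The
following holds for almost every $x$ with $U(x)\notin Z$. For every unit vector
$e$ with $g_U(x)(e,e)>0$ there is $\xi\in\Sigma_{U(x)}$ such that
\[
\partial_e\,d(z,U)(x)=-\sqrt{g_U(x)(e,e)}\;\cos\angle_{U(x)}(\xi,z)
\qquad\text{for all }z\in Z .
\]
\end{lemma}

\begin{proof}
At almost every $x$, the approximate limit defining $g_U(x)$ and the approximate
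derivatives of the functions $d(z,U)$, $z\in Z$, are true limits along one set of
density one at $x$. This set contains points $x_j\to x$ with
$(x_j-x)/|x_j-x|\to e$. Along a subsequence, the directions from $U(x)$ to
$U(x_j)$ converge to some $\xi$. Now apply (A3).
\end{proof}

\section{The interior continuity}

One cannot add a test function to a map with values in $X$, but one can move the
map along gradient flows. Since these flows only run forward in time, the
condition for a critical point is one-sided.

\begin{definition}[weakly harmonic maps]\label{def:WH}
A map $u\in W^{1,2}_{\rm loc}(\Omega,X)$ is \emph{weakly harmonic} if the
following holds. For every Lipschitz $K$-concave function $F$, with any $K$, and
every $0\le\eta\in C_c^\infty(\Omega)$, the range-variation
$u^t(x)=\Phi_F^{t\eta(x)}(u(x))$ satisfies
\[
\liminf_{t\downarrow0}\frac1t\int_\Omega\big(|\nabla u^t|^2-|\nabla u|^2\big)\ge0 .
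\]
\end{definition}

\begin{definition}[stationary harmonic maps]\label{def:SH}
A weakly harmonic map $u$ is \emph{stationary} if, for every
$\phi\in C_c^\infty(\Omega,\R^2)$, the domain-variation
$u_t(x)=u(x+t\phi(x))$ satisfies
\[
\frac{d}{dt}\Big|_{t=0}\int_\Omega\big(|\nabla u_t|^2-|\nabla u|^2\big)=0 .
\]
\end{definition}

Only two consequences of these definitions enter the proof. We state the theorem
in terms of them, so that it also covers the classical notions of stationarity
(see Corollary \ref{cor:classical}).

\begin{theorem}\label{thm:main}
For $n\ge1$, $v>0$ and $\Lambda\ge2$ there are positive constants
$\alpha,\varepsilon_0,C$ with the following property. Let
$X\in\mathcal{A}(n,v)$, let $\Omega\subset\R^2$ be open, and let
$u\in W^{1,2}_{\rm loc}(\Omega,X)$. Suppose that the Hopf differential of $u$ is
holomorphic and that, in the sense of distributions,
\begin{equation}\label{eq:H}
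\Delta(F_z\circ u)\le\Lambda|\nabla u|^2\qquad\text{for every }z\in X .
\end{equation}
Then $u$ has a representative in $C^{0,\alpha}_{\rm loc}(\Omega,X)$. If
$\D_{2R}(x_0)\subset\Omega$ and $E(u;\D_{2R}(x_0))\le\varepsilon_0$, then
\begin{equation}\label{eq:holder}
d(u(x),u(x'))\le C\,E(u;\D_{2R}(x_0))^{1/2}\Big(\frac{|x-x'|}{R}\Big)^{\alpha},
\qquad x,x'\in\D_R(x_0).
\end{equation}
Every stationary harmonic map satisfies the hypotheses with $\Lambda=3$.
\end{theorem}

The hypotheses are conformally invariant, so the theorem also applies on any
Riemann surface. From now on, $c$ and $C$ denote positive constants that depend
only on $n$, $v$ and $\Lambda$.

\subsection{The domain-variations}

The first assertion below is classical (see \cite{Sch}). The second is our
version of \cite[Proposition 1]{Lin}.

\begin{proposition}\label{prop:qc}
\begin{enumerate}
\item The Hopf differential of a stationary harmonic map is holomorphic.
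\item Let $u$ satisfy the hypotheses of Theorem \ref{thm:main} on $\D_2$, with
$0<E:=E(u;\D_2)<\infty$. Put
\[
\kappa=\sqrt{2E},\qquad U(x)=(u(x),\kappa x)\in Y,\qquad\lambda=|\nabla U| .
\]
Then $\lambda\ge\kappa$ and $E(U;\D_{3/2})\le30E$. Moreover, on $\D_{3/2}$,
\begin{align}
g_U(e,e)&\ge\tfrac14\lambda^2&&\text{a.e., for all unit vectors }e,\label{eq:qc}\\
\Delta(F_p\circ U)&\le\Lambda\lambda^2&&\text{for all }p\in Y.\label{eq:HY}
\end{align}
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The form $g_{u_t}$ is the pull-back of $g_u$ by $x\mapsto x+t\phi(x)$.
Changing variables and differentiating at $t=0$, we get
\[
\int\big(2g_u-|\nabla u|^2I\big):D\phi=0 .
\]
These are the Cauchy--Riemann equations for $\varphi$ in weak form, and Weyl's
lemma applies.

(2) We have $g_U=g_u+\kappa^2I$ and $\lambda^2=|\nabla u|^2+2\kappa^2$. Hence
$E(U;\D_{3/2})\le(1+9\pi)E\le30E$. Since $|\varphi|\le|\nabla u|^2$, the mean
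value property on discs of radius $\frac12$ gives $|\varphi|\le4E/\pi\le\kappa^2$
on $\D_{3/2}$. The least eigenvalue of $g_U$ is therefore at least
$\frac12(|\nabla u|^2+\kappa^2)\ge\frac14\lambda^2$.

For $p=(z,a)$ we have $F_p\circ U=\min\{f,1\}$, where
$f=F_z\circ u+|\kappa x-a|^2$. Also
$\Delta f\le\Lambda|\nabla u|^2+4\kappa^2\le\Lambda\lambda^2$. Kato's inequality
now gives \eqref{eq:HY}.
\end{proof}

\subsection{The range-variations}

We first derive \eqref{eq:H} from Definition \ref{def:WH}. We then construct the
admissible annuli and use them to prove the Hardy inequality.

\begin{proposition}\label{prop:range}
A weakly harmonic map satisfies \eqref{eq:H} with $\Lambda=3$.
\end{proposition}

\begin{proof}
Take $F=F_z$ and $K=3$. By \eqref{eq:flow}, the map $(s,p)\mapsto\Phi^s_F(p)$ is
Lipschitz for bounded $s$, so $u^t\in W^{1,2}_{\rm loc}$. Apply \eqref{eq:flow}
to the points $u(x)$, $u(x')$ and the times $t\eta(x)$, $t\eta(x')$. Divide by
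$|x-x'|^2$ and take approximate limits. For almost every $x$ and all $e$,
\[
g_{u^t}(e,e)\le e^{6t\eta}\big(g_u(e,e)+2t\,\partial_e\eta\,\partial_e(F\circ u)
+4t^2(\partial_e\eta)^2\big).
\]
Taking the trace and integrating, we obtain from Definition \ref{def:WH}
\[
0\le\int\big(6\eta|\nabla u|^2+2\nabla\eta\cdot\nabla(F\circ u)\big).\qedhere
\]
\end{proof}

Let $0<\tau<\frac18$ and $T\ge4$. Both will be fixed in Proposition
\ref{prop:coord}. For $q\in Y$ and $0<s\le1$, let $P_q(s)$ be the largest
cardinality of a set $Z\subset\{y:d(q,y)=s\}$ such that
\begin{equation}\label{eq:sep}
\tilde\angle(z,q,z')\ge\tau\qquad\text{for all distinct }z,z'\in Z .
\end{equation}
By (A1) and (A2), the function $P_q$ is nonincreasing and $1\le P_q\le P_0$, for
an integer $P_0=P_0(N,\tau)$.

\begin{definition}[admissible annuli]\label{def:adm}
Let $0<r\le S\le\frac1{4T}$. The annulus $\{y:r\le d(q,y)\le S\}$ is
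\emph{admissible} if $P_q(r/2)=P_q(TS)$. A \emph{frame} for it is a set $Z$ of
$P_q(R)$ points at distance $R=TS$ from $q$ which satisfies \eqref{eq:sep}.
\end{definition}

\begin{proposition}\label{prop:coord}
One can choose $\tau$ and $T$, depending only on $n$ and $v$, so that the
following holds. Let $Z$ be a frame for an admissible annulus
$\{r\le d(q,\cdot)\le S\}$. Let $d(q,y)\le S$ and $\xi\in\Sigma_y$. Then there is
$z\in Z$ with
\[
|\cos\angle_y(\xi,z)|\ge\tau/16 .
\]
If in addition $d(q,y)\ge r$, then $z$ can be chosen so that $d(z,y)<R$.
\end{proposition}

\begin{proof}
Step $1^\circ$. Let $s=d(q,y)\in[r,S]$ and $Z_y=\{z\in Z:d(z,y)<R\}$. We claim
that
\begin{equation}\label{eq:many}
\#Z_y\ge c_1\tau^{1-N},\qquad c_1=c_1(n,v)>0 .
\end{equation}
Fix unit speed shortest paths $\gamma_z$ from $q$ to the points $z\in Z$. Let
$y'\in B_{s/8}(y)$ and $s'=d(q,y')$. Then $r/2\le s'\le R$, so $P_q(s')=\#Z$. By
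(A1) the points $\gamma_z(s')$ satisfy \eqref{eq:sep}, and no further point can
be added to them. Hence $\tilde\angle(y',q,\gamma_z(s'))<\tau$ for some $z$, and
\[
d(y',\gamma_z(s'))\le\tau\sinh s'\le2\tau s .
\]
For this $z$ we have $d(z,y)\le R-s'+2\tau s+s/8<R$, so $z\in Z_y$.

Thus $B_{s/8}(y)$ is covered by the closed $2\tau s$-neighborhoods of the arcs
$\gamma_z([\frac78s,\frac98s])$, $z\in Z_y$. Each of these is covered by at most
$1/\tau$ balls of radius $3\tau s$. So \eqref{eq:vol} gives
$cs^N\le C\,\#Z_y\,\tau^{N-1}s^N$, which is \eqref{eq:many}. Since the annulus is
nonempty, we also get $\#Z\ge c_1\tau^{1-N}$.

Step $2^\circ$. Let $d(q,y)\le S$, let $z,z'\in Z$ be distinct, and put
$\theta=\tilde\angle(z,y,z')$. Applying \eqref{eq:half} at $q$ and at $y$, we find
\[
\sin^2\frac\theta2\ge\frac{\sin^2(\tau/2)\sinh^2R-\sinh^2S}{\sinh^2(R+S)} .
\]
As $T\to\infty$, the right side tends to $\sin^2(\tau/2)$, uniformly in
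$R\le\frac14$. So $\theta\ge\tau/2$ once $T\ge T(\tau)$.

Step $3^\circ$. For each $z\in Z$ choose a direction $\xi_z$ from $y$ to $z$ with
$\angle(\xi,\xi_z)=\angle_y(\xi,z)$. By Step $2^\circ$ and (A1), these directions
are $\frac\tau2$-separated. If $|\cos\angle_y(\xi,z)|<\tau/16$, then
$|\angle(\xi,\xi_z)-\frac\pi2|\le\frac\tau8$. By Lemma \ref{lem:equator}, this
happens for at most $C(N)\tau^{2-N}$ points $z$. Fix $\tau$ so small that
$C(N)\tau<c_1$, and then fix $T$. Both assertions now follow from Step $1^\circ$.
\end{proof}

The next proposition plays the role of the nested admissible balls of
\cite{Lin}.

\begin{proposition}\label{prop:nested}
Let $q\in Y$.
\begin{enumerate}
\item[(a)] There is an admissible annulus centered at $q$ with $r=S\ge S_*$, where
$S_*=\frac1{4T}(2T)^{-P_0}$.
\item[(b)] Let $0<s_0\le\frac1{4T}$ and $s_k=2^{-k}s_0$. Call $k\ge0$ \emph{good}
if the annulus $\{s_{k+1}\le d(q,\cdot)\le s_k\}$ is admissible, and \emph{bad}
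otherwise. At most $L=P_0(1+\log_2 4T)$ indices are bad. If $j,j+1,\dots,l$ are
good, then $\{s_{l+1}\le d(q,\cdot)\le s_j\}$ is admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The function $P_q$ takes the same value at two consecutive radii among
$\frac14(2T)^{-j}$, $0\le j\le P_0$.

(b) The index $k$ is good exactly when $P_q$ is constant on
$I_k=[s_{k+2},Ts_k]$. The intervals $I_k$ and $I_{k'}$ are disjoint if
$|k-k'|>\log_24T$, and $P_q$ is nonconstant on at most $P_0$ disjoint intervals.
This bounds the number of bad indices. Consecutive intervals overlap, which gives
the last assertion.
\end{proof}

\begin{proposition}[Hardy inequality]\label{prop:hardy}
Let $U\in W^{1,2}_{\rm loc}(\Omega,Y)$ and $\lambda=|\nabla U|>0$ satisfy
\eqref{eq:qc} and \eqref{eq:HY} on $\Omega$. Then, for every $q\in Y$ and every
Lipschitz function $\zeta\ge0$ with compact support in $\Omega$,
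\begin{equation}\label{eq:hardy}
\int\frac{\zeta\lambda^2}{d(q,U)}\le C_0\int\big(\lambda|\nabla\zeta|+\zeta\lambda^2\big),
\qquad C_0=C_0(n,v,\Lambda).
\end{equation}
\end{proposition}

\begin{proof}
Write
\[
d_q=d(q,U),\qquad
B=\int\big(\lambda|\nabla\zeta|+\zeta\lambda^2\big),\qquad
m(s)=\frac1s\int_{\{d_q\le s\}}\zeta\lambda^2 .
\]
Let $\chi(t)=\min\{1,(2-t)_+\}$. By mollification, \eqref{eq:HY} may be tested
with any bounded nonnegative $W^{1,2}$ function of compact support. We call these
\emph{test functions}.

\smallskip
\textbf{Step 1: The distance functions of a frame.}
Let $Z$ be a frame for an admissible annulus $\{r\le d(q,\cdot)\le S\}$, and put
\[
b_z=R-d(z,U),\qquad z\in Z .
\]
Then $|b_z|\le d_q$ and $|\nabla b_z|\le\lambda$. Let $\psi$ be a test function
that vanishes where $d_q\ge R/2$. On $\{\psi\ne0\}$ the function $f=F_z\circ U$
satisfies $\sqrt f=d(z,U)>R/2$. We test \eqref{eq:HY} with
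$\psi/(2\max\{\sqrt f,R/2\})$ and obtain
\begin{equation}\label{eq:bz}
\int\nabla b_z\cdot\nabla\psi
=-\int\nabla f\cdot\nabla\frac{\psi}{2\sqrt f}-\int\frac{\psi|\nabla f|^2}{4f^{3/2}}
\le\frac\Lambda R\int\psi\lambda^2 .
\end{equation}
Put $c_2=\frac14(\tau/16)^2$. We combine Lemma \ref{lem:direction}, Proposition
\ref{prop:coord} and \eqref{eq:qc}. At almost every point of the indicated sets,
and for every unit vector $e$,
\begin{align}
\sum_z(\partial_eb_z)^2&\ge c_2\lambda^2&&\text{on }\{d_q\le S\},\label{eq:nd1}\\
\sum_z\big(\partial_e(b_z)_+\big)^2&\ge c_2\lambda^2&&\text{on }\{r\le d_q\le S\}.\label{eq:nd2}
\end{align}

\smallskip
\textbf{Step 2: The estimate on an admissible annulus.}
Put
\[
\beta_z=(b_z)_+,\qquad w=\Big(r^2+\sum_z\beta_z^2\Big)^{1/2},\qquad
\psi=\zeta\,\chi(d_q/S).
\]
Apply \eqref{eq:bz} with the test function $\psi\beta_z/w$ and sum over $z$. Since
$w\nabla w=\sum_z\beta_z\nabla b_z$, this gives
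\begin{equation}\label{eq:w}
\int\frac\psi w\Big(\sum_z|\nabla\beta_z|^2-|\nabla w|^2\Big)
\le-\int\nabla w\cdot\nabla\psi+\frac{\Lambda\sqrt{P_0}}R\int\psi\lambda^2 .
\end{equation}
By the Cauchy--Schwarz inequality, $(\partial_ew)^2\le\sum_z(\partial_e\beta_z)^2$
for every $e$. At a given point, choose an orthonormal basis $e_1,e_2$ of $\R^2$
with $\partial_{e_2}w=0$. Then
\[
\sum_z|\nabla\beta_z|^2-|\nabla w|^2\ge\sum_z(\partial_{e_2}\beta_z)^2 .
\]
So the integrand on the left of \eqref{eq:w} is nonnegative. On
$\{r\le d_q\le S\}$ we have $w\le\sqrt{1+P_0}\,d_q$, and by \eqref{eq:nd2} the
integrand there is at least $c\,\zeta\lambda^2/d_q$. On the right of \eqref{eq:w}
we use $|\nabla w|\le\sqrt{P_0}\,\lambda$ and
$|\nabla\psi|\le|\nabla\zeta|+S^{-1}\zeta\lambda\mathbf 1_{\{d_q\le2S\}}$. We
conclude that
\begin{equation}\label{eq:run}
\int_{\{r\le d_q\le S\}}\frac{\zeta\lambda^2}{d_q}\le C\big(B+m(2S)\big).
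\end{equation}

\smallskip
\textbf{Step 3: The estimate on a ball.}
Now let $Z$ be a frame for the annulus of Proposition \ref{prop:nested}(a), so
that $R\ge S\ge S_*$. Let $s\le S_*/2$ and $\psi=\zeta\,\chi(d_q/s)$. On
$\{\psi\neq0\}$ we have $0\le b_z+2s\le4s$. Apply \eqref{eq:bz} with the test
function $\psi(b_z+2s)$, sum over $z$, and use \eqref{eq:nd1}. This gives
\[
c_2\int\psi\lambda^2\le4sP_0\int\lambda|\nabla\psi|
+\frac{4sP_0\Lambda}{S_*}\int\psi\lambda^2 .
\]
Fix $s_0=c_2S_*/(8P_0\Lambda)$, which is less than $S_*/2$. For $s\le s_0$ the last
term can be absorbed on the left. Hence
\begin{equation}\label{eq:ball}
m(s)\le C\Big(B+\int_{\{s<d_q<2s\}}\frac{\zeta\lambda^2}{d_q}\Big),\qquad0<s\le s_0 .
\end{equation}

\smallskip
\textbf{Step 4: Crossing the gaps.}
With $s_k=2^{-k}s_0$, put
\[
a_k=\int_{\{s_{k+1}\le d_q<s_k\}}\frac{\zeta\lambda^2}{d_q},\qquad
\mu_k=B+\max_{-1\le i\le k}m(s_i),\qquad k\ge0 .
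\]
Clearly $\mu_0\le CB$. For every $k$ we have $a_k\le2m(s_k)$ and
$m(s_{k+1})\le2m(s_k)$, so that
\begin{equation}\label{eq:bad}
a_k+\mu_{k+1}\le4\mu_k .
\end{equation}
Suppose $j,\dots,l$ are good. Proposition \ref{prop:nested}(b) and \eqref{eq:run}
give $\sum_{k=j}^la_k\le C\mu_j$. Then \eqref{eq:ball} gives
$m(s_{k+1})\le C(B+a_k)\le C\mu_j$ for $j\le k\le l$. Thus
\begin{equation}\label{eq:good}
\sum_{k=j}^la_k+\mu_{l+1}\le C\mu_j ,
\end{equation}
with $C$ independent of $l-j$.

Any initial segment $\{0,\dots,k\}$ splits into at most $2L+1$ blocks, each of
which is a single bad index or a string of good indices. Apply \eqref{eq:bad} or
\eqref{eq:good} to the blocks in turn. We get $\sum_ka_k\le CB$ and
$\sup_km(s_k)\le CB$. The second bound shows that $\zeta\lambda^2=0$ almost
everywhere on $\{d_q=0\}$. The set $\{d_q\ge s_0\}$ contributes at most $B/s_0$ to
the left side of \eqref{eq:hardy}, and the proof is complete.
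\end{proof}

In the following lemma the geometry of the target enters only through
\eqref{eq:hardy}.

\begin{lemma}[Key Lemma]\label{lem:key}
There are $\varepsilon_1>0$ and $\theta\in[\frac12,1)$, depending only on $C_0$,
with the following property. Let $U\in W^{1,2}_{\rm loc}(\D_2,Y)$ and
$\lambda=|\nabla U|>0$. Suppose that \eqref{eq:hardy} holds for all $q\in Y$ and
all Lipschitz $\zeta\ge0$ with compact support in $\D_2$. If
$a:=E(U;\D_2)\le\varepsilon_1$, then
\[
E(U;\D_1)\le\theta a .
\]
\end{lemma}

\begin{proof}
Put $\sigma=\sqrt a$, and fix a Borel representative of $U$.

\smallskip
\textbf{Step 1: A smooth metric on the disc.}
Let $\eta_\epsilon$ be a standard mollifier, with $\epsilon<\frac14$. On
$\overline{\D}_{7/4}$ define
\[
\omega=\lambda*\eta_\epsilon,\qquad
\delta(x)=\int\eta_\epsilon(x-x')\,d(U(x),U(x'))\,dx' .
\]
The function $\omega$ is smooth and positive, and $\int_{\D_{7/4}}\omega^2\le a$.
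Apply the Lebesgue differentiation theorem to $d(z,U)$, for $z$ in a countable
dense set. It shows that $\delta\to0$ almost everywhere as $\epsilon\to0$. We fix
$\epsilon$ so small that
\begin{equation}\label{eq:G}
\int_{\D_{7/4}\cap\{\delta>\sigma\}}\lambda^2\le\frac a4 .
\end{equation}
By Fubini's theorem and the Cauchy--Schwarz inequality, there is
$r\in(\frac32,\frac74)$ with $\int_{\partial\D_r}\omega\le7\sigma$. Let $D=\D_r$
and $G=D\cap\{\delta\le\sigma\}$. Let $d_\omega$ be the length metric on
$\overline D$ with line element $\omega|dx|$. We claim that
\begin{equation}\label{eq:dom}
d(U(x),U(x'))\le d_\omega(x,x')+2\sigma\qquad\text{for }x,x'\in G .
\end{equation}
Indeed, let $f=d(U(x'),U(\cdot))$. Then $|\nabla(f*\eta_\epsilon)|\le\omega$ and
$|f*\eta_\epsilon-f|\le\delta$ everywhere on $\overline D$, and $f(x')=0$.

\smallskip
\textbf{Step 2: Cutting along level sets.}
Let $\rho=d_\omega(\cdot,\partial D)$. It is Lipschitz, with
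$|\nabla\rho|\le\omega$. By the coarea formula, the function
$\ell(t)=\int_{\{\rho=t\}}\omega\,d\mathcal H^1$ satisfies
$\int_0^\infty\ell\le a$. Hence the set
\[
J=\{t>0:\ell(t)\le\sigma\}
\]
omits a subset of $(0,\infty)$ of measure at most $\sigma$.

Let $t\in J$, and let $V$ be a component of $\{\rho>t\}$. Every point of
$\{\rho\le t\}$ is joined to $\partial D$ inside this set by a shortest path. So
$\{\rho\le t\}\cup(\mathbb S^2\setminus D)$ is compact and connected. In the
sphere, each component of the complement of a compact connected set has connected
boundary (see \cite{New}). Therefore $\partial V$ is a connected subset of
$\{\rho=t\}$, and its $d_\omega$-diameter is at most $\ell(t)\le\sigma$. A
shortest path from $x\in V$ to $\partial D$ reaches $\partial V$ after length
$\rho(x)-t$. It follows that
\[
d_\omega(x,x')\le(\rho(x)-t)+(\rho(x')-t)+\sigma\qquad\text{for }x,x'\in V .
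\]
If $V$ meets $G$, choose $x_V\in V\cap G$ with
$\rho(x_V)\le\inf_{V\cap G}\rho+\sigma$, and put $q_V=U(x_V)$. By \eqref{eq:dom},
\begin{equation}\label{eq:root}
d(q_V,U(x))\le2(\rho(x)-t)+4\sigma\qquad\text{for }x\in V\cap G .
\end{equation}

\smallskip
\textbf{Step 3: The energy far from the boundary.}
Let $M>2$ be a constant, to be chosen below, and assume $M\sigma\le1$. Define
\[
\Theta(s)=\big(\min\{s/\sigma,\,1,\,2-s\}\big)_+ .
\]
Then $\Theta=1$ on $[\sigma,1]$, $\int\Theta\le2$ and $\int|\Theta'|=2$. The
function $\zeta=\Theta(\rho-t)\mathbf 1_V$ is Lipschitz and has compact support in
$D$. Apply \eqref{eq:hardy} with this $\zeta$ and with $q=q_V$. Use
\eqref{eq:root}, and sum over the components $V$ that meet $G$. For every
$t\in J$ we obtain
\[
\int_{G\cap\{\rho>t\}}\frac{\Theta(\rho-t)\,\lambda^2}{2(\rho-t)+4\sigma}
\le C_0\int_D\big(|\Theta'(\rho-t)|\,\omega\lambda+\Theta(\rho-t)\lambda^2\big).
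\]
Integrate this over $t\in J$. The integral of the right side is at most
$2C_0\int_D(\omega\lambda+\lambda^2)\le4C_0a$.

For the left side, consider a point $x\in G$ with $\rho(x)\ge M\sigma$. As $t$
runs through $J$, the number $s=\rho(x)-t$ takes every value in
$(\sigma,M\sigma)$ outside a set of measure at most $\sigma$. Since
$1/(2s+4\sigma)$ is decreasing, $\lambda^2(x)$ receives a weight of at least
\[
\int_{2\sigma}^{M\sigma}\frac{ds}{2s+4\sigma}=\frac12\log\frac{M+2}4 .
\]
Choose $M$ so that this number equals $16C_0$. Then
\begin{equation}\label{eq:far}
\int_{G\cap\{\rho\ge M\sigma\}}\lambda^2\le\frac a4 .
\end{equation}

\smallskip
\textbf{Step 4: The energy near the boundary.}
Let $G'=G\cap\{\rho<M\sigma\}$, and suppose it is nonempty. Take $q\in U(G')$. The
$\omega$-length of $\partial D$ is at most $7\sigma$, so \eqref{eq:dom} gives
$d(q,U)\le(2M+9)\sigma$ on $G'$. Let $\zeta$ satisfy $\zeta=1$ on $\D_1$,
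$\zeta=0$ outside $\D_{3/2}$, $0\le\zeta\le1$ and $|\nabla\zeta|\le2$. Put
$b=E(U;\D_2\setminus\D_1)$. By \eqref{eq:hardy} and the Cauchy--Schwarz
inequality,
\begin{equation}\label{eq:near}
\int_{G'\cap\D_1}\lambda^2\le C_1\big(\sqrt{ab}+a^{3/2}\big),
\end{equation}
where $C_1$ depends only on $C_0$. This holds trivially if $G'$ is empty.

Choose $\varepsilon_1=\min\{M^{-2},(4C_1)^{-2}\}$. Adding \eqref{eq:G},
\eqref{eq:far} and \eqref{eq:near}, we get
\[
a-b=E(U;\D_1)\le\tfrac34a+C_1\sqrt{ab} .
\]
Since $b\le\sqrt{ab}$, this implies $\frac a4\le(1+C_1)\sqrt{ab}$. The lemma
follows with $\theta=1-\frac1{16}(1+C_1)^{-2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The last assertion of the theorem is contained in Propositions \ref{prop:qc}(1)
and \ref{prop:range}. Put $\varepsilon_0=\varepsilon_1/30$. Every point of
$\Omega$ is the center of a disc on which the energy is at most $\varepsilon_0$,
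so it is enough to prove \eqref{eq:holder}. After translating and dilating the
domain, we may assume that $x_0=0$ and $R=1$. We may also assume that
$E=E(u;\D_2)>0$, since otherwise $u$ is constant on $\D_2$.

Let $U$ be the map of Proposition \ref{prop:qc}(2). Then
$E(U;\D_{3/2})\le30E\le\varepsilon_1$. By Proposition \ref{prop:hardy}, $U$
satisfies \eqref{eq:hardy} on $\D_{3/2}$. That inequality is invariant under
translations and dilations of the domain. Hence Lemma \ref{lem:key} applies to
every disc $\D_r(x)$ with $x\in\D_1$ and $r\le\frac12$, and it gives
\[
E(U;\D_{r/2}(x))\le\theta\,E(U;\D_r(x)).
\]
Define $\alpha$ by $2^{-2\alpha}=\theta$. Iterating, we obtain
\[
E(u;\D_r(x))\le E(U;\D_r(x))\le CE\,r^{2\alpha},\qquad x\in\D_1,\quad r\le\tfrac12 .
\]
By Morrey's Dirichlet growth theorem, each function $d(z,u)$ has a representative
whose $C^{0,\alpha}(\D_1)$-seminorm is at most $C\sqrt E$. Let $z$ range over a
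countable dense subset of $X$. This gives \eqref{eq:holder} for all $x,x'$ outside
a null set. Since $X$ is complete, $u$ has a representative that satisfies
\eqref{eq:holder} on all of $\D_1$.\qed

\subsection{Consequences and examples}\label{ss:ex}

\begin{corollary}\label{cor:classical}
Theorem \ref{thm:main} applies in each of the following cases.
\begin{enumerate}
\item $X\in\mathcal A(n,v)$ is a closed Riemannian manifold, and $u$ is a
stationary harmonic map in the usual sense. In particular, \eqref{eq:holder} holds
with constants that involve no upper curvature bound and no injectivity radius.
\item $X=\mathbf Q_Q(\R^n)$, and $u$ is weakly stationary-harmonic in the sense of
\cite{Lin}.
\end{enumerate}
\end{corollary}

\begin{proof}
In both cases the Hopf differential is holomorphic, as in Proposition
\ref{prop:qc}(1). It remains to check \eqref{eq:H}.

(1) For smooth $F$ we have
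$\Delta(F\circ u)=\sum_j\nabla^2F(\partial_ju,\partial_ju)$. By \cite{GW}, $F_z$ is
a uniform limit of smooth functions whose Hessians are at most $3+o(1)$. So
\eqref{eq:H} holds with $\Lambda=3$.

(2) The target has curvature $\ge0$, and its unit balls have volume at least
$c(n,Q)$. The range-variations show that $|u|^2$ is subharmonic, so $u$ is locally
bounded. They also give
\[
\Delta P(u)=\sum_jD^2P(u)(\partial_ju,\partial_ju)
\]
when $P(y_1,\dots,y_Q)=\sum_ip(y_i)$ and $p$ is a polynomial on $\R^n$. This
identity is preserved under sums and products, and such $P$ generate the
$\mathfrak S_Q$-invariant polynomials. By $C^2$ approximation, it holds for every
smooth invariant $P$. The lift of $F_z$ to $(\R^n)^Q$ is invariant, and it becomes
concave when $|y|^2$ is subtracted. Mollifying it gives \eqref{eq:H} with
$\Lambda=2$.
\end{proof}

\begin{corollary}
Let $X\in\mathcal A(n,v)$.
\begin{enumerate}
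\item Every nonconstant stationary harmonic map from $\R^2$ or $\mathbb S^2$ into
$X$ has energy greater than $\varepsilon_0(n,v)$.
\item A stationary harmonic map $u:\D_1\to X$ with finite energy and continuous
trace is continuous on $\overline\D_1$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $R\to\infty$ in \eqref{eq:holder}. For $\mathbb S^2$, use stereographic
projection first.

(2) Let $x\in\D_1$, $r=1-|x|$ and $\bar x=x/|x|$. Put
$E_x=E(u;\D_1\cap\D_{2r}(\bar x))$, which tends to $0$ uniformly as $r\to0$. By
\eqref{eq:holder}, the oscillation of $u$ on $\D_{r/2}(x)$ is at most
$C\sqrt{E_x}$ for small $r$. By the Courant--Lebesgue lemma, there is
$s\in(\frac r2,\frac{3r}2)$ such that $u$ maps the arc
$\D_1\cap\partial\D_s(\bar x)$ to a curve of length at most $C\sqrt{E_x}$, whose
endpoints are given by the trace. This arc meets $\D_{r/2}(x)$. So $u(x)$ is
within $C\sqrt{E_x}$ of a value of the trace taken within distance $2r$ of
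$\bar x$.
\end{proof}

\begin{remark}\rm
The following examples show that Theorem \ref{thm:main} is sharp in several
respects.
\begin{enumerate}
\item[(a)] \emph{The Hopf differential cannot be ignored.} Hirsch and Spolaor
\cite{HS} constructed a discontinuous $\mathbf Q_2(\R)$-valued map on a disc which
is critical for all range-variations. By the proof of Corollary
\ref{cor:classical}(2), it satisfies \eqref{eq:H}.

\item[(b)] \emph{The volume bound cannot be dropped.} Let $X$ be the punctured
unit disc with its complete metric of curvature $-1$, and let $u(x)=x$ on
$\D_{1/2}$. This map is conformal, has finite energy, and is harmonic away from
$0$. It satisfies \eqref{eq:H} because each $F_z\circ u$ equals $1$ near $0$. But
it is unbounded near $0$.

\item[(c)] \emph{The exponent must depend on $v$.} Let $X$ be the flat cone of
total angle $2\pi\gamma$, where $0<\gamma<1$. Let $u$ send $re^{it}$ to the point
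with polar coordinates $(r^\gamma,\gamma t)$. This map is conformal and satisfies
\eqref{eq:H} away from $0$. It also does so across $0$, since a point has zero
capacity. Its H\"older exponent at $0$ is exactly $\gamma$.

\item[(d)] \emph{A lower Ricci bound is not enough for the uniform estimate.} The
rescaled Eguchi--Hanson metrics are Ricci flat and uniformly noncollapsed. They
contain totally geodesic two-spheres of arbitrarily small area, so
\eqref{eq:holder} cannot hold for them with uniform constants.
\end{enumerate}
\end{remark}

\end{document}
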